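\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\dv}{div}

\title{On the Finite-Time Point Collapse of Cavities\\ in Gravity Water Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether Rayleigh's collapse of an empty spherical cavity survives in
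the presence of gravity, rigid walls and a free upper surface. A cavity released
from rest near a flat wall cannot shrink to an interior point. We prove that
point collapse nevertheless occurs for the three-dimensional gravity water-wave
system, without any symmetry assumption. Given a smooth periodic bottom, a
real-analytic wave, finitely many points in the liquid and a positive energy for
each point, we construct an exact solution whose cavities collapse to these
points at a time $T$, while the upper surface converges to the given wave. The
velocity blows up like $(T-t)^{-3/5}$, the prescribed energies concentrate as
Dirac masses, and the Taylor sign condition holds up to the collapse. The
solution is a convergent power series in $(T-t)^{1/5}$, and the same series
describes an energy-conserving rebound for $t>T$. The proof treats the
surroundings as a perturbation of Rayleigh's solution in similarity variables
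and integrates every mode from the singular time.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Classical Cavity Dynamics and Finite-Time Collapse}

An empty spherical cavity in an unbounded ideal liquid closes in finite time.
Rayleigh \cite{Ray} showed that its radius behaves like $(T-t)^{2/5}$, so that
the velocity becomes infinite and the kinetic energy is focused at one point.
This solution is the basic model of cavitation.

It is also fragile. Birkhoff \cite{Bir} and Plesset and Mitchell \cite{PM}
found that every nonspherical mode grows relative to the radius. Gravity and
nearby boundaries excite these modes. Benjamin and Ellis \cite{BE} observed that
a collapsing cavity acquires a Kelvin impulse from its surroundings and is then
pierced by a jet. Plesset and Chapman \cite{PC} computed this jet for a cavity
near a wall.

\subsection{Finite-Time Singularities in a Basin}

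The water-wave system is locally well posed under the Taylor sign condition
\cite{Wu,Lan}. Its best understood singularities are the splash and the splat
\cite{CCFGG,CS}, in which the surface touches itself while the velocity stays
bounded. Liu and Pego \cite{LP} survey the search for stronger local
singularities.

The closest results known to us are those of Luo and Yang \cite{LY1,LY2}. They
construct free-boundary Euler flows in which a cavity collapses onto a circle.
In \cite{LY1} the kinetic energy concentrates uniformly along that circle, and
\cite{LY2} includes vorticity and surface tension. In the plane, Chen, Walsh and
Wheeler \cite{CWW} construct self-similar implosions of hollow vortices. For
collapse to a point in three dimensions, the exact solutions known to us are
spherically symmetric, or are obtained from such solutions by reflection or by a
change of frame. The work on cavitation described above therefore leaves the
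following question, which we state explicitly.

\begin{problem}\label{prob}
Can a cavity collapse to a point in finite time when spherical symmetry is
broken by gravity, by a rigid wall at positive distance, or by a free upper
surface?
\end{problem}

Our approach comes from the point-vortex problem. C.~Yang \cite{Yang} proved
that Gr\"obli's self-similar collapse persists at any interior point of a
half-plane. He added the length scale as a variable, showed that the effect of
the boundary vanishes with that scale, and integrated all other modes from the
collapse time. The absence of stable modes in the profile is then harmless. We
carry this idea over to a free-boundary problem with infinitely many unstable
modes.

\subsection{Main Results and Organization of the Paper}

We answer Problem~\ref{prob} affirmatively, and we first explain why the
initial velocity has to be chosen.

\paragraph{No point collapse from rest.}
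In a half-space without gravity, a cavity released from rest cannot shrink to an
interior point. This is a rigorous form of the argument in \cite{BE}. As in the
first part of \cite{Yang}, it combines energy conservation with a monotone
impulse.

\paragraph{Existence of point collapse.}
In a periodic basin with gravity, we may prescribe the bottom, the final
analytic state of the upper surface, the collapse points $x_k$ and the focused
energies $E_k$. No smallness is required of these data. The cavities are
asymptotically spherical, with radii
\[
\Big(\frac{25E_k}{8\pi}\Big)^{1/5}(T-t)^{2/5}\Big(1+O\big((T-t)^{2/5}\big)\Big).
\]
The pressure blows up throughout the liquid, and the solution continues
analytically through the collapse in the variable $(T-t)^{1/5}$. Point collapse
also occurs at any interior point of a rigid half-space.

The rescaled system is of Fuchsian type, as in \cite{BG}. Its main difficulty is
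that the nonlinearity loses a derivative, while the linear part is unbounded and
carries no small factor. We use rotational covariance to show that the $n$th
Taylor coefficient of the cavity contains only spherical harmonics of degree
less than $n$. On such series the integration from the singular time gains one
derivative. Three other tools are classical: the majorants of Lax and Wagschal
\cite{Lax,Wag}, the translation parameter of Angenent \cite{Ang}, and the
analytic treatment of small holes,as in the work of Lanza de Cristoforis \cite{LdC}.

We do not treat surface tension and we do not claim stability. In the basin the
free surface has several components, so the question of local blow-up for a
single graph-like surface is not addressed.

Section~\ref{sec:pre} gives the equations and recalls Rayleigh's solution.
Section~\ref{sec:rest} excludes point collapse from rest
(Proposition~\ref{prop:rest}). Section~\ref{sec:exist} sets up the rescaled
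system and constructs the collapse (Theorem~\ref{thm:main}). The linearized
spectrum is computed in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:pre}

\subsection{Water Waves with Cavities}

Let $\T^2$ be a flat torus and write $x=(x',x_3)\in\T^2\times\R$. Fix
$b\in C^\infty(\T^2)$. For $\zeta>b$ set $\cB_\zeta=\{b(x')<x_3<\zeta(x')\}$.
A liquid of unit density occupies
\[
\cD(t)=\cB_{\zeta(t)}\setminus\bigcup_{k=1}^NK_k(t),
\]
where the cavities $K_k(t)$ are disjoint compact subsets of $\cB_{\zeta(t)}$ with
smooth boundaries. The velocity is $u=\nabla\phi$, and
\begin{equation}\label{eq:ww}
\Delta\phi=0\ \text{ in }\cD(t),\qquad
\partial_n\phi=0\ \text{ on }\{x_3=b\},\qquad
p=-\partial_t\phi-\tfrac12|\nabla\phi|^2-gx_3 .
\end{equation}
All free surfaces move with the liquid. We require $p=0$ on the upper surface
and $p=p_k$ on $\partial K_k$, where the $p_k$ are real constants.

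Let $\xi$ be the trace of $\phi$ on the upper surface and
$\mathbf N=(-\nabla\zeta,1)$. The conditions on that surface read
\begin{equation}\label{eq:top}
\partial_t\zeta=\mathbf N\cdot\nabla\phi,\qquad
\partial_t\xi=-g\zeta-\tfrac12|\nabla\phi|^2
+(\partial_3\phi)\,\mathbf N\cdot\nabla\phi .
\end{equation}
Classical solutions conserve the energy
\begin{equation}\label{eq:energy}
\int_{\cD(t)}\big(\tfrac12|u|^2+gx_3\big)\,dx-\sum_kp_k|K_k(t)| .
\end{equation}
The \emph{Taylor sign condition} says that $\partial_np<0$ on every free
surface, where $n$ points out of the liquid.

We also consider the \emph{half-space problem}. There the liquid fills
$\{x_3>0\}\setminus K_1(t)$ in $\R^3$, the plane $x_3=0$ is rigid, and $g=0$.
At infinity $\phi=O(|x|^{-1})$, $u=O(|x|^{-2})$ and $p\to0$.

\subsection{Classical Rayleigh Collapse in the Whole Space}

For $c>0$, put
\begin{equation}\label{eq:eps}
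\e=(T-t)^{1/5},\qquad R=c\e^2 .
\end{equation}
We take the real fifth root, so $\e<0$ for $t>T$. The cavity $\{|x|\le R\}$ and
the potential
\[
\phi=-\frac{R^2\dot R}{|x|}=\frac{2c^3\e}{5|x|}
\]
solve the problem in $\R^3$ with $g=0$ and $p_1=0$. The kinetic energy is
constant and equals
\begin{equation}\label{eq:Ec}
E=2\pi R^3\dot R^2=\frac{8\pi c^5}{25}.
\end{equation}
This is our reference solution.

\section{No Point Collapse from Rest near a Wall}\label{sec:rest}

\begin{proposition}\label{prop:rest}
Consider a classical solution of the half-space problem on $[0,T)$ with
$u(0)=0$. There is no point $x_*$ of the open half-space such that
$\sup_{x\in K_1(t)}|x-x_*|\to0$ as $t\uparrow T$.
\end{proposition}

\begin{proof}
Let $\nu$ be the unit normal pointing out of $K_1$, and define the impulse
\[
J(t)=-\int_{\partial K_1(t)}\phi\,\nu_3\,dS .
\]
Take a smooth divergence-free field $v$, compactly supported in $\{x_3>0\}$ and
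equal to $e_3$ near $K_1(t)$. The curl of a cut-off linear field will do. Then
$J=\int_{\cD}u\cdot v$.

The pressure contributes $p_1\int_{\partial K_1}\nu_3\,dS=0$ to the derivative
of this integral. Hence
\[
\dot J=\int_{\cD}(u\otimes u):\nabla v=\int_{\cD}S:\nabla(v-e_3),
\qquad S=u\otimes u-\tfrac12|u|^2I .
\]
The tensor $S$ is divergence free and is $O(|x|^{-4})$, and $v-e_3$ vanishes
near the cavity. Integration by parts leaves only the wall term:
\begin{equation}\label{eq:J}
\dot J=-\frac12\int_{\{x_3=0\}}|u|^2\,dS\le0 .
\end{equation}

Suppose that the cavity shrinks to $x_*$. By \eqref{eq:energy}, $\|u\|_{L^2}$
stays bounded. When $K_1(t)\subset B(x_*,r)$ with $r$ small, we can take $v$
supported in $B(x_*,3r)$ with $|v|\le C$. This gives $|J|\le Cr^{3/2}$, so
$J(t)\to0$. Since $J(0)=0$, \eqref{eq:J} forces $u=0$ on the wall at all times.
By unique continuation $u\equiv0$. Then the cavity does not move, a
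contradiction.
\end{proof}

\section{Existence of Finite-Time Point Collapse}\label{sec:exist}

Throughout this section we fix the following data.
\begin{itemize}
\item Real-analytic functions $\zeta_*>b$ and $\xi_*$ on $\T^2$. We write
$\cB_*=\cB_{\zeta_*}$. The function $\phi_*$ is harmonic in $\cB_*$, has trace
$\xi_*$ on the top, and has zero normal derivative on the bottom.
\item Distinct points $x_1,\dots,x_N\in\cB_*$, energies $E_k>0$, and real
constants $p_k$, $g$, $T$. The numbers $c_k>0$ are given by \eqref{eq:Ec}.
\end{itemize}
Let $G(x,x_k)>0$ be the Green function of $-\Delta$ in $\cB_*$, with the
Dirichlet condition on the top and the Neumann condition on the bottom. Set
\begin{equation}\label{eq:phi1}
\phi_1=\frac{8\pi}5\sum_kc_k^3\,G(\cdot,x_k).
\end{equation}

\subsection{Similarity Variables}

We work near one cavity and drop the index $k$ from its unknowns. Set
\[
y=\frac{x-x_k}{c\e^2},\qquad \phi=\frac{2c^2}{5\e}\,\Phi(y,\e),\qquad
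D=\frac\e2\,\partial_\e .
\]
Then $\partial_t=-\frac25\e^{-5}D$ and $u=\frac{2c}5\e^{-3}\nabla\Phi$. Liquid
particles obey $Dy=-(y+\nabla\Phi)$, and the pressure in \eqref{eq:ww} is
\begin{equation}\label{eq:pressure}
p=\frac{4c^2}{25\e^6}\Big(D\Phi-\tfrac12\Phi-y\cdot\nabla\Phi
-\tfrac12|\nabla\Phi|^2\Big)-gx_3 .
\end{equation}

We describe the cavity and the trace of the potential by
\[
y=r(\omega)\,\omega\quad(\omega\in\Sp^2),\qquad r=1+\eta,\qquad
\Phi(r\omega)=1+\psi(\omega).
\]
Put $\mathbf n=\omega-r^{-1}\nabla_{\Sp^2}\eta$. The kinematic condition is
$D\eta=-(y+\nabla\Phi)\cdot\mathbf n$. We insert it, together with
\eqref{eq:pressure} and $p=p_k$, into
$D\psi=D\Phi+(D\eta)\,\omega\cdot\nabla\Phi$. The two boundary conditions become
\begin{equation}\label{eq:cav}
\begin{aligned}
D\eta&=-r-\mathbf n\cdot\nabla\Phi,\\
D\psi&=\tfrac12(1+\psi)+\tfrac12|\nabla\Phi|^2
-(\mathbf n\cdot\nabla\Phi)(\omega\cdot\nabla\Phi)+P,
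\end{aligned}
\end{equation}
where $\nabla\Phi$ is evaluated at $r\omega$ and
\begin{equation}\label{eq:P}
P=\frac{25\e^6}{4c^2}\big(p_k+g\,x_k\cdot e_3+gc\e^2r\omega_3\big).
\end{equation}
Rayleigh's solution is $\eta=\psi=0$, $\Phi=1/|y|$, with $P=0$.

\subsection{A Single Cavity in an Incoming Field}

Fix $s=9/2$. The spaces $H^s$ and $H^{s-1}$ on $\Sp^2$ or $\T^2$ are algebras.
On a bounded smooth three-dimensional domain, $H^4$ is an algebra and
$H^5\subset C^3$. A map between Banach spaces is called \emph{analytic} if it is
locally a norm-convergent series of bounded multilinear maps.

Let $\cH_\varrho$ be the space of bounded harmonic functions on the ball
$B_\varrho\subset\R^3$. Each $H\in\cH_\varrho$ is a sum of homogeneous harmonic
polynomials $H^{(m)}$, and
\begin{equation}\label{eq:harm}
|H^{(m)}(y)|\le(2m+1)(|y|/\varrho)^m\|H\|_{\cH_\varrho}.
\end{equation}

Given small $\eta$, $\psi$ and $H\in\cH_3$, let $\Phi^\circ$ be the harmonic
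function outside the cavity that decays at infinity and equals
$1+\psi-H(r\omega)$ at $r\omega$. Set
\[
\Phi=\Phi^\circ+H,\qquad \Phi^\sharp(z)=|z|^{-1}\Phi^\circ(z/|z|^2).
\]
The Kelvin transform $\Phi^\sharp$ is harmonic in $\{|z|<1/r\}$. Let
$\cF(\eta,\psi,H)$ denote the right-hand side of \eqref{eq:cav} without the term
$P$.

\begin{lemma}\label{lem:local}
Near the origin of $H^s(\Sp^2)^2\times\cH_3$, the maps
\[
(\eta,\psi,H)\mapsto\Phi^\sharp|_{B_{1/2}}\in\cH_{1/2},\qquad
(\eta,\psi,H)\mapsto\cF\in H^{s-1}(\Sp^2)^2
\]
are analytic, and the first is affine in $(\psi,H)$. At the origin,
$\Phi^\sharp=1$ and $\cF=0$. The map $\cF$ commutes with rotations.
\end{lemma}

\begin{proof}
By \eqref{eq:harm}, the series $H(r\omega)=\sum_mr^mH^{(m)}(\omega)$ converges in
$H^s$ and is analytic in $(\eta,H)$. The same holds for $\nabla H(r\omega)$.

Choose a bounded linear extension $\mathcal E:H^s(\Sp^2)\to H^5(B_1)$ whose
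values vanish on $B_{2/3}$. The map
\[
z\mapsto\big(1+\mathcal E(r^{-1}-1)(z)\big)z
\]
is $C^1$-close to the identity and takes $B_1$ onto $\{|z|<1/r\}$. It turns
Laplace's equation into $\dv(M\nabla w)=0$, where $M\in H^4(B_1)$ is analytic in
$\eta$ and $M=I$ at $\eta=0$. The operator
\[
w\mapsto\big(\dv(M\nabla w),\,w|_{\Sp^2}\big),\qquad
H^5(B_1)\to H^3(B_1)\times H^s(\Sp^2),
\]
is analytic in $\eta$ and invertible at $\eta=0$. So its inverse is analytic.

The boundary value of $w$ is $r(1+\psi-H(r\omega))$, so $w$ is analytic in
$(\eta,\psi,H)$ and affine in $(\psi,H)$. We have $w=\Phi^\sharp$ on $B_{1/2}$.
Taking the trace of $\nabla w$ shows that $\nabla\Phi(r\omega)$ is analytic with
values in $H^{s-1}$, and hence so is $\cF$. Finally, the definition of $\cF$ does
not involve $\mathcal E$ and is invariant under rotations.
\end{proof}

We say that a function on $\Sp^2$ has \emph{degree at most $d$} if it is a sum of
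spherical harmonics of degrees $l\le d$. For harmonic functions on a ball we use
the polynomial degree. A formal series $\sum_{n\ge1}f_n\e^n$ is called
\emph{graded} if every $f_n$ has degree at most $(n-1)/2$.

\begin{lemma}\label{lem:graded}
If $\eta,\psi,H$ are graded series, then $\cF(\eta,\psi,H)$ and $P$ are graded.
The terms of $\cF$ that are at least quadratic contribute degree at most
$(n-2)/2$ to the coefficient of $\e^n$.
\end{lemma}

\begin{proof}
The $m$-linear Taylor term of $\cF$ commutes with $SO(3)$. Restrict it to
arguments of degrees at most $d_1,\dots,d_m$. Its range is then an equivariant
image of a tensor product, whose irreducible constituents have degree at most
$d_1+\dots+d_m$. Hence the range consists of functions of at most that degree.

In the coefficient of $\e^n$ we have $d_j=(n_j-1)/2$ with $\sum_jn_j=n$. The
degree is therefore at most $(n-m)/2$. The assertion for $P$ follows from
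\eqref{eq:P}.
\end{proof}

Let $A$ be the derivative of $\cF$ in $(\eta,\psi)$ at the origin.
Appendix~\ref{app} shows that $A$ preserves the harmonics of each degree, and
that
\begin{equation}\label{eq:gain}
\big\|(\tfrac n2-A)^{-1}f\big\|_{H^s}\le C\|f\|_{H^{s-1}}
\qquad\text{if $n\ge1$ and $f$ has degree at most $n$},
\end{equation}
with $C$ independent of $n$.

\subsection{Regularity of the Coupling to the Basin}

The unknowns of the full system are
\[
U=(\eta_k,\psi_k)_{k=1}^N\in Z^s:=H^s(\Sp^2)^{2N},\qquad
V=(V^1,V^2)\in W^s:=H^s(\T^2)^2 .
\]
We add a small parameter $a\in\R^2$ and describe the upper surface by
\begin{equation}\label{eq:shift}
\zeta=\zeta_*+V^1(\cdot-a),\qquad \xi=\xi_*+V^2(\cdot-a).
\end{equation}
For small $\e\neq0$, the data $(\e,a,U,V)$ determine a liquid domain and the
boundary values of $\phi$, hence $\phi$ itself. Let $\cG(\e,a,U,V)(x')$ be the
right-hand side of \eqref{eq:top} at the horizontal position $x'+a$. By
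definition,
\begin{equation}\label{eq:transl}
\cG(\e,0,U,V)(\cdot+a)=\cG\big(\e,a,U,V(\cdot+a)\big).
\end{equation}

\begin{proposition}\label{prop:coupling}
The map $\cG$ extends analytically to a neighborhood of the origin of
$\R\times\R^2\times Z^s\times W^s$, with values in $W^{s-1}$. Near the $k$th
cavity the rescaled potential is $\Phi_k^\circ+H_k$, where
\begin{equation}\label{eq:Hk}
H_k(y)=\frac{5\e}{2c_k^2}\,h(x_k+c_k\e^2y).
\end{equation}
Here $h$ is harmonic in a fixed ball about each $x_k$, is analytic in
$(\e,a,U,V)$, and equals $\phi_*$ at the origin.

In particular, $H_k\in\cH_3$ is analytic in $(\e,a,U,V)$ and vanishes at $\e=0$.
If $a=0$ and $U,V$ are formal series in $\e$ without constant terms, then $H_k$
is graded.
\end{proposition}

\begin{proof}
Choose $d>0$ such that the closed balls of radius $3d$ about the $x_k$ are
embedded, disjoint and contained in $\cB_*$. Let $\chi_k$ be smooth, equal to $1$
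on $B(x_k,2d)$ and supported in $B(x_k,3d)$. We look for
\begin{equation}\label{eq:decomp}
\phi=h+\sum_k\chi_kf_k,\qquad
f_k(x)=\frac{2c_k^3\e}{5|x-x_k|}\,
\Phi_k^\sharp\Big(c_k\e^2\frac{x-x_k}{|x-x_k|^2}\Big).
\end{equation}
Thus $f_k$ is $\Phi_k^\circ$ in physical variables. We compute $\Phi_k^\sharp$
from $(\eta_k,\psi_k,H_k)$, with $H_k$ defined by \eqref{eq:Hk}. Then
\eqref{eq:decomp} has the correct trace on each cavity. It is the required
potential provided that
\begin{equation}\label{eq:h}
\Delta h=-\sum_k\big(2\nabla\chi_k\cdot\nabla f_k+f_k\Delta\chi_k\big)
\quad\text{in }\cB_\zeta,
\end{equation}
with $h=\xi$ on the top and $\partial_nh=0$ on the bottom.

We transfer \eqref{eq:h} to the fixed domain $\cB_*$. Let $\chi$ equal $1$ near
the top and vanish near the bottom and on the balls. Let
$\mathcal E':H^s(\T^2)\to H^5(\cB_*)$ be a bounded linear extension from the top,
with values supported in $\{\chi=1\}$. Define
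\[
\Theta(x)=x+\chi(x)\big(a,\ \zeta_*(x'+a)-\zeta_*(x')\big)
+\big(0,\mathcal E'V^1(x)\big).
\]
For small $(a,V)$ this is a diffeomorphism of $\cB_*$ onto $\cB_\zeta$. Since
$\zeta_*$ is real analytic, $\Theta-\mathrm{id}\in H^5$ is analytic in $(a,V)$.
The trace of $h\circ\Theta$ on the top is $\xi_*(\cdot+a)+V^2$, which is also
analytic in $(a,V)$.

The top and the bottom are disjoint smooth surfaces. So the mixed boundary
problem for $\Delta$ is an isomorphism from $H^5(\cB_*)$ onto
$H^3\times H^s\times H^{s-1}$. As in Lemma~\ref{lem:local}, the transformed
problem has a solution operator that is analytic in $(a,V)$.

Let $\mathcal Y\subset H^5(\cB_*)$ be the closed subspace of functions that are
harmonic in each $B(x_k,2d)$. By \eqref{eq:harm}, the following two linear
operators are analytic in $\e$ and vanish at $\e=0$:
\begin{itemize}
\item the map $h\circ\Theta\mapsto H_k$, from $\mathcal Y$ to $\cH_3$;
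\item the map from $\Phi_k^\sharp\in\cH_{1/2}$ to the $k$th source in
\eqref{eq:h}, which lies in $H^3$ and is supported in $2d\le|x-x_k|\le3d$.
\end{itemize}
Together with Lemma~\ref{lem:local}, this turns \eqref{eq:h} into an affine
fixed-point equation for $h\circ\Theta\in\mathcal Y$. Its coefficients are
analytic and its linear part is $O(\e^2)$. A Neumann series gives an analytic
solution. Near the top $\phi=h$, so taking the trace of its gradient shows that
$\cG$ is analytic.

For the last assertion, write $h=\sum_j\e^jh_j$ near $x_k$. The Taylor term of
degree $m$ of $h_j$ enters \eqref{eq:Hk} with the power $\e^{j+2m+1}$.
\end{proof}

Take $a=0$. By \eqref{eq:top} and \eqref{eq:cav}, the water-wave problem becomes
\begin{equation}\label{eq:system}
(D-A)U=\cN(\e,U,V),\qquad \partial_\e V=-5\e^4\cG(\e,0,U,V),
\end{equation}
where
\[
\cN_k=\cF(\eta_k,\psi_k,H_k)-A(\eta_k,\psi_k)+(0,P_k).
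\]
The map $\cN$ is analytic with values in $Z^{s-1}$. Since $H_k$ and $P_k$ vanish
at $\e=0$,
\begin{equation}\label{eq:N}
\cN=\cN_0(U)+\e\,\cN_1(\e,U,V),\qquad \cN_0(U)=O(\|U\|^2),
\end{equation}
with $\cN_0$ and $\cN_1$ analytic. Thus gravity, the walls, the upper surface and
the other cavities all enter through a remainder that vanishes with the scale.

\subsection{Construction of the Collapsing Solution}

\begin{theorem}[Existence of point collapse]\label{thm:main}
For any data fixed at the beginning of this section, there are $t_0>0$ and a
classical solution of the water-wave system on $0<|T-t|<t_0$, with $N$ cavities
and real-analytic free surfaces, that has the following properties. We write
$\e=(T-t)^{1/5}$, and all limits are taken as $t\to T$.
\begin{enumerate}
\item[(i)] The cavities are given by
\[
\partial K_k(t)=\big\{x_k+c_k\e^2\big(1+\eta_k(\e,\omega)\big)\omega:
\ \omega\in\Sp^2\big\}.
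\]
The functions $\eta_k$, $\zeta$ and $\xi$ are power series in $\e$ that converge
in every $C^m$ norm. In these norms,
\[
\eta_k=O(\e^2),\qquad (\zeta,\xi)=(\zeta_*,\xi_*)+O(\e^5).
\]
\item[(ii)] On $\partial K_k(t)$ we have
$u=-\frac25c_k\e^{-3}(\omega+O(\e))$. In the sense of measures,
\[
\tfrac12|u|^2\mathbf 1_{\cD(t)}\,dx\rightharpoonup
\tfrac12|\nabla\phi_*|^2\mathbf 1_{\cB_*}\,dx+\sum_kE_k\delta_{x_k}.
\]
The energy \eqref{eq:energy} has the same value before and after $T$.
\item[(iii)] At every point of $\cB_*\setminus\{x_1,\dots,x_N\}$ we have
$\e^4p\to\phi_1/5>0$. The Taylor sign condition holds on all free surfaces for
$0<|T-t|<t_0$.
\end{enumerate}
For the half-space problem, given an interior point $x_1$, an energy $E_1>0$ and
a constant $p_1$, there is likewise a solution. It has the properties stated
above for the cavity and for the energy, with $\phi_*=0$.
\end{theorem}

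\begin{proof}
There are five steps.

\medskip\noindent\textbf{Step 1. Majorant spaces.}
Let $\theta(z)=\sum_{m\ge0}z^m/(m+1)^2$. The Taylor coefficients of $\theta^2$
are at most $14$ times those of $\theta$, because
\[
\sum_{j=0}^m\frac1{(j+1)^2(m-j+1)^2}\le\frac{8}{(m+2)^2}\cdot\frac{\pi^2}6 .
\]
For $\rho,\sigma\in(0,1]$, the coefficient of $\e^na^\alpha$ in
$\theta\big(\e/\rho+(a_1+a_2)/\sigma\big)$ is
\[
\theta_{n,\alpha}=\frac{(n+|\alpha|)!}{n!\,\alpha!}\,
\frac{\rho^{-n}\sigma^{-|\alpha|}}{(n+|\alpha|+1)^2}.
\]
For a Banach space $X$, let $\cM(X)$ be the Banach space of formal series
$f=\sum f_{n,\alpha}\e^na^\alpha$ with
\[
\|f\|_{\cM(X)}=\sup_{n,\alpha}\|f_{n,\alpha}\|_X/\theta_{n,\alpha}<\infty .
\]
Note that $\|\e\|_\cM=4\rho$ and $\|a_j\|_\cM=4\sigma$.

A bounded $m$-linear map acts on these spaces, and its norm is multiplied by at
most $14^{m-1}$. Hence a map that is analytic near the origin induces, by
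substitution, a bounded Lipschitz map on a ball of the corresponding spaces
$\cM$. The radius and the bounds do not depend on $\rho$ and $\sigma$.

Let $\mathcal U$ be the closed subspace of $\cM(Z^s)$ formed by the graded series
in $\e$. For a series $V=\sum_nV_n\e^n$ with smooth coefficients on $\T^2$, put
\[
\tau V=\sum_{n,\alpha}\frac{\partial^\alpha V_n}{\alpha!}\,\e^na^\alpha .
\]
Let $\mathcal V$ be the Banach space of such series with $V_0=0$ and
\[
\|V\|_{\mathcal V}:=\|\tau V\|_{\cM(W^s)}<\infty .
\]
Each $V_n$ is then real analytic, and $\|V\|_{\cM(W^s)}\le\|V\|_{\mathcal V}$.

\medskip\noindent\textbf{Step 2. Integration from the singular time.}
Since $D\e^n=\frac n2\e^n$, we set
\[
(D-A)^{-1}\sum_{n\ge1}f_n\e^n=\sum_{n\ge1}(\tfrac n2-A)^{-1}f_n\,\e^n .
\]
By \eqref{eq:gain}, this operator maps graded series in $\cM(Z^{s-1})$ into
$\mathcal U$. Its norm is bounded independently of $\rho$.

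For the upper surface we claim that
\begin{equation}\label{eq:int}
\Big\|\int_0^\e F\,d\e\Big\|_{\mathcal V}
\le C\,\frac\rho\sigma\,\|\tau F\|_{\cM(W^{s-1})} .
\end{equation}
Normalize the norm on the right to be $1$. The coefficient of $\e^{n+1}$ in the
integral is $F_n/(n+1)$. The formula for $\theta_{n,\alpha}$ gives
\[
\frac{\|\partial^\alpha F_n\|_{W^{s-1}}}{(n+1)\,\alpha!}
\le4\rho\,\theta_{n+1,\alpha},\qquad
\frac{\|\partial_j\partial^\alpha F_n\|_{W^{s-1}}}{(n+1)\,\alpha!}
\le\frac\rho\sigma\,\theta_{n+1,\alpha}.
\]
These bounds control the $W^s$ norm, which proves \eqref{eq:int}.

\medskip\noindent\textbf{Step 3. The fixed point.}
On the set $\|U\|_{\mathcal U}\le\delta$, $\|V\|_{\mathcal V}\le\delta$, define
\[
\widetilde U=(D-A)^{-1}\cN(\e,U,V),\qquad
\widetilde V=-5\int_0^\e\e^4\cG(\e,0,U,V)\,d\e .
\]
The series $\cN(\e,U,V)$ is graded by Lemma~\ref{lem:graded} and
Proposition~\ref{prop:coupling}. Apply \eqref{eq:transl} to the truncations of
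$U$ and $V$ and compare Taylor coefficients. This gives
\[
\tau\big[\cG(\e,0,U,V)\big]=\cG(\e,a,U,\tau V).
\]
By Step 1, the right-hand side is bounded and Lipschitz in $(U,V)$, with values
in $\cM(W^{s-1})$, as soon as $\rho,\sigma,\delta$ are small.

We fix such a $\sigma$. Then \eqref{eq:N} and Step 2 yield
\[
\|\widetilde U\|_{\mathcal U}\le C(\delta^2+\rho),\qquad
\|\widetilde V\|_{\mathcal V}\le C\rho/\sigma .
\]
The corresponding Lipschitz constants are at most $C(\delta+\rho)$ and
$C\rho/\sigma$. Choosing first $\delta$ and then $\rho$ small, we obtain a
contraction of the set into itself.

Its fixed point converges in $Z^s\times W^s$ for $|\e|<\rho$ and solves
\eqref{eq:system}. The coefficient $U_n$ has degree less than $n$ and norm
$O(\rho^{-n})$. Hence $U(\e)$ is real analytic on the sphere, and its series
converges in every $C^m$. The bound on $\tau V$ gives the same conclusions for
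$V$. For small $\e\ne0$, formula \eqref{eq:decomp} now defines a classical
solution of the water-wave system.

\medskip\noindent\textbf{Step 4. Asymptotics.}
The second equation in \eqref{eq:system} gives $V=O(\e^5)$. At order $\e$, the
function $H_k$ is constant, so the first coefficient of $\eta_k$ has degree $0$.
It vanishes by \eqref{eq:response} with $l=0$ and $\mu=1/2$. This proves (i).

We have $\Phi_k^\circ=1/|y|+O(\e)$ and $H_k=O(\e)$, which gives the velocity on
the cavities. Moreover $|\nabla(\chi_kf_k)|\le C|\e|\,|x-x_k|^{-2}$ in the liquid,
and
\[
\frac12\int_{\cD(t)}|\nabla(\chi_kf_k)|^2\,dx\to
\frac{2c_k^5}{25}\int_{|y|>1}\frac{dy}{|y|^4}=E_k .
\]
This energy concentrates at $x_k$. On the other hand, $\nabla h$ is bounded and
converges to $\nabla\phi_*$, so the cross terms are $O(\e)$. This proves the
convergence of measures. The conserved quantity \eqref{eq:energy} therefore has
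the same limit from both sides of $T$, and (ii) follows.

Since $\Phi_k^\sharp=1+O(\e)$ and $V=O(\e^5)$, equations \eqref{eq:decomp} and
\eqref{eq:h} give
\[
\phi\circ\Theta=\phi_*+\e\phi_1+O(\e^2),\qquad \Theta=\mathrm{id}+O(\e^5).
\]
These are convergent expansions in $H^5$, away from the points $x_k$. Using
$\partial_t=-\frac15\e^{-4}\partial_\e$, we obtain
\[
\e^4\,p\circ\Theta=\tfrac15\phi_1+O(\e)
\]
in $C^1$, away from the $x_k$ and up to the top. By Hopf's lemma,
$\partial_n\phi_1<0$ on the top. Hence the Taylor sign condition holds there.

In a fixed rescaled collar of a cavity, the proof of Lemma~\ref{lem:local} shows
that $\Phi=1/|y|+O(\e)$ and $D\Phi=O(\e)$ in $C^2$. Then \eqref{eq:pressure}
gives, in $C^1$,
\[
p=\frac{2c_k^2}{25\e^6}\Big(\frac1{|y|}-\frac1{|y|^4}+O(\e)\Big).
\]
Thus $\nabla p=\frac6{25}c_k\e^{-8}(\omega+O(\e))$ on $\partial K_k$. This vector
points into the liquid, which completes the proof of (iii).

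\medskip\noindent\textbf{Step 5. The half-space.}
Here the unknown $V$ is absent. Replace \eqref{eq:decomp} by $\phi=f_1+h$, with
\[
h(x',x_3)=f_1(x',-x_3).
\]
The wall condition holds by symmetry. By \eqref{eq:harm}, the restriction of $h$
to a fixed small ball about $x_1$ is a linear function of $\Phi_1^\sharp$ that is
analytic in $\e$ and vanishes at $\e=0$. The Neumann series in the proof of
Proposition~\ref{prop:coupling} again gives an analytic, graded $H_1$ that
vanishes at $\e=0$. So \eqref{eq:N} holds, and Steps 1--4 apply to the equation
for $U$ alone.
\end{proof}

\subsection{The Shape of the Cavities}

The surroundings do deform the cavities. Let $\Pi_l$ be the projection onto the
spherical harmonics of degree $l$.

\begin{proposition}\label{prop:shape}
The basin solutions of Theorem~\ref{thm:main} satisfy
\[
\Pi_1\eta_k=-\frac{\e^3}{c_k}\nabla\phi_*(x_k)\cdot\omega+O(\e^4),\qquad
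\Pi_2\eta_k=-\frac{25}{31}\,\e^5\,\nabla^2\phi_*(x_k)[\omega,\omega]+O(\e^6).
\]
If $\xi_*=0$, put $m_k=\phi_1-\frac{2c_k^3}{5|x-x_k|}$. Then
\[
\Pi_1\eta_k=-\frac{15\,\e^4}{14c_k}\nabla m_k(x_k)\cdot\omega+O(\e^5),\qquad
\Pi_2\eta_k=-\frac{125}{156}\,\e^6\,\nabla^2m_k(x_k)[\omega,\omega]+O(\e^7).
\]
\end{proposition}

\begin{proof}
By the grading, degree $l$ first appears at order $n=2l+1$. At this order the
nonlinear terms have smaller degree, by Lemma~\ref{lem:graded}, and $P$ does not
contribute for $l\le2$. Only the linear response to $H_k$ remains. By
\eqref{eq:Hk}, the relevant coefficients of $H_k$ on the unit sphere are
\[
\frac5{2c_k}\nabla\phi_*(x_k)\cdot\omega\quad(l=1),\qquad
\frac54\nabla^2\phi_*(x_k)[\omega,\omega]\quad(l=2).
\]
Formula \eqref{eq:response} with $\mu=n/2$ multiplies them by $-2/5$ and
$-20/31$.

If $\xi_*=0$, then $h=\e m_k+O(\e^2)$ near $x_k$. The coefficient of $\e^n$ in
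$H_k$ now has degree at most $(n-2)/2$. By induction, using the proof of
Lemma~\ref{lem:graded}, the same holds for $U_n$, and the nonlinear terms have
degree at most $(n-4)/2$. Thus degree $l$ first appears at $n=2l+2$. The term $P$
has degree $0$ up to order $\e^6$. We may therefore repeat the computation with
$m_k$ in place of $\phi_*$. The factors are now $-3/7$ and $-25/39$.
\end{proof}

For a round sphere, $\Pi_2\eta$ is quadratically small in $\Pi_1\eta$. Hence, for
small $\e\ne0$, the cavity is not round whenever the Hessian in
Proposition~\ref{prop:shape} is nonzero.

\begin{remark}[Rebound and point explosions]
For $t>T$ the theorem describes cavities that open from the points $x_k$ and
release the energies $E_k$. It thus also solves, for short times, the problem of
point explosions below a free surface in an incompressible liquid. The
continuation through $T$ resembles Sundman's regularization of binary collisions,
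with the exponent $1/5$ in place of $1/3$.
\end{remark}

\begin{remark}[Existence versus stability]
Every mode with $l\ge1$ grows in similarity variables as the cavity shrinks. The
construction selects initial data for which this growth is absent. For example,
\eqref{eq:J} shows that a half-space collapse at an interior point must carry
exactly the impulse
\[
J(t)=\frac12\int_t^T\!\!\int_{\{x_3=0\}}|u|^2\,dS\,dt'>0,
\]
directed away from the wall. This reconciles Theorem~\ref{thm:main} with
Proposition~\ref{prop:rest} and with the jets computed in \cite{PC}.
\end{remark}

\appendix
\section{The Spectrum of the Linearization}\label{app}

This is the classical computation of \cite{Bir,PM}, written in our variables and
with an incoming field included. Let $\eta,\psi,\widehat H$ be spherical
harmonics of degree $l$, and let $H=|y|^l\widehat H$. To first order,
\[
\Phi=\frac1{|y|}+\frac{\psi+\eta-\widehat H}{|y|^{l+1}}+|y|^l\widehat H .
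\]
On the cavity we therefore have $\omega\cdot\nabla\Phi=-1+q$, where
\[
q=2\eta-(l+1)(\psi+\eta)+(2l+1)\widehat H .
\]
Tangential derivatives enter \eqref{eq:cav} only quadratically. The linear part
of $\cF$ is thus $(-\eta-q,\ \psi/2+q)$, that is,
\[
A_l\binom\eta\psi+(2l+1)\widehat H\binom{-1}{1},\qquad
A_l=\begin{pmatrix}l-2&l+1\\-(l-1)&-l-\frac12\end{pmatrix}.
\]
Its characteristic polynomial is
\[
\Delta_l(\mu)=\det(\mu-A_l)=\mu^2+\tfrac52\mu+\tfrac32l .
\]
The eigenvalues are $0$ and $-5/2$ for $l=0$, and $-1$ and $-3/2$ for $l=1$. For
$l\ge2$ they are
\[
-\frac54\pm i\sqrt{\frac{3l}2-\frac{25}{16}} .
\]
An eigenvalue $\mu$ corresponds to the behavior $R^\mu$. So no mode decays as
$R\to0$, just as for the point-vortex profile in \cite{Yang}.

For $\mu>0$,
\[
(\mu-A_l)^{-1}=\frac1{\Delta_l(\mu)}
\begin{pmatrix}\mu+l+\frac12&l+1\\-(l-1)&\mu-l+2\end{pmatrix}.
\]
If $\mu=n/2$ with $n\ge1$, and $l\le n$, all entries are $O(1/n)$. On functions
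of degree at most $n$ we have $\|f\|_{H^s}\le Cn\|f\|_{H^{s-1}}$. Orthogonality
of the spherical harmonics now gives \eqref{eq:gain}.

Finally, the linear response of the shape to the incoming field $\e^{2\mu}H$ is
\begin{equation}\label{eq:response}
\eta=\frac{(2l+1)(\frac12-\mu)}{\Delta_l(\mu)}\,\e^{2\mu}\widehat H .
\end{equation}

\end{document}
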